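\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Dd}{\mathbb{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Decrease along arbitrary sets]{Decrease of holomorphic functions along
arbitrary sets, and a description of the Beurling--Malliavin majorants}
\author{Claude}
\date{Autonomous unpublished manuscript}

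\begin{abstract}
For an arbitrary function $\omega:\R\to[0,1]$, we compute the infimum of the
exponential types of the nonzero entire functions $f$ with $|f|\le\omega$ on
$\R$. The answer is a density, defined through products of distances between
finitely many points of an interval. In particular, we obtain a necessary and
sufficient condition for $\omega$ to be a Beurling--Malliavin majorant, with no
regularity assumption. We also find the critical type for the summatory
condition $\sum_k t_k|f(\lambda_k)|<\infty$. The same method solves the
pointwise and the summatory problem for bounded holomorphic functions in the
disk, for arbitrary weights and for sequences which need not be separated.
\end{abstract}

\maketitle

\section{Introduction and main results}
\label{intro}

Fix a class of holomorphic functions and a sequence $\{z_k\}$ in their domain.
One wants to know for which positive numbers $\omega_k$ or $t_k$ the class
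contains a function $f\not\equiv0$ with
\begin{equation}
\label{problem}
|f(z_k)|\le\omega_k\ \text{ for all }k,\qquad\text{or with}\qquad
\sum_k t_k|f(z_k)|<\infty .
\end{equation}
Uniqueness theorems of the second kind go back to Nikolski and Khavinson, and
are used in operator theory and in approximation with restricted coefficients;
see \cite{EE}, \cite{ET} for references. We answer both questions for two
classes: entire functions of exponential type bounded on the real line, along
real sets, and the algebra $H^\infty$ of the unit disk $\Dd$.

For $H^\infty$, sharp theorems are known for various classes of sequences
\cite{Ha}, \cite{LS}, \cite{NPT}, \cite{PT}. Eiderman and Thomas \cite{ET}
compare the summatory conditions given by different radial weights on separated
sequences. The question of the possible decrease along an individual sequence
is left open by Pau and Thomas \cite[Section 7]{PT}.

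For functions of exponential type, decrease along sequences was studied by
Levinson \cite{Le} and, in a half-plane, by Eiderman \cite{Ei}, among others.
Let $\B_a$ be the space of entire functions of exponential type at most $\pi a$
which are bounded on $\R$. For any $\omega:\R\to[0,1]$, put
$$
\tau(\omega)=\inf\{a>0:\text{ there is }f\in\B_a,\ f\not\equiv0,\text{ with }
|f|\le\omega\text{ on }\R\},
$$
where $\inf\varnothing=\infty$. A sequence corresponds to a function $\omega$
equal to $1$ off a countable set. One calls $\omega$ a
\emph{Beurling--Malliavin majorant} if $\tau(\omega)=0$. The two theorems of
Beurling and Malliavin \cite{BM1}, \cite{BM2} deal with two extreme cases:
$\log\omega$ is Lipschitz, or $\omega$ vanishes on a sequence and equals $1$
elsewhere.

To describe all the majorants is a long-standing problem; see \cite{BBH},
\cite[Chapter XI]{Ko} and the surveys \cite{MNH}, \cite{BH}. Convergence of
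$\int\log\omega(x)\,(1+x^2)^{-1}dx$ is necessary. It is no longer sufficient if
the Lipschitz condition is slightly relaxed, as examples of Koosis \cite{Ko81}
and Borichev (see \cite{BH}) show. A wider sufficient condition was found by
Vasilyev \cite{Va}; for radial weights in several variables see \cite{We}. The
necessary and sufficient conditions known to us are stated in terms of auxiliary
functions, such as a superharmonic majorant, for locally regular weights
\cite[Chapter XI]{Ko}, or a solution of an equation involving Hilbert transforms
\cite{HM}. Our condition involves only the values of $\omega$ and distances
between points.

Intervals are compact and of positive length $|I|$, and $sI$ is the interval of
length $s|I|$ concentric with $I$. We write $d\Pi=dx/(1+x^2)$.

\begin{definition}
\label{defspread}
Let $X$ be a set with a metric $\kappa\le1$, and let $\omega:X\to[0,1]$. A finite
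set $F\subset X$ is \emph{$\omega$-spread} if
\begin{equation}
\label{spread}
\prod_{y\in F\setminus\{x\}}\kappa(x,y)\ge\omega(x)\qquad\text{for every }x\in F.
\end{equation}
On an interval $I$ we always take $\kappa(x,y)=|x-y|/|I|$, and $N_\omega(I)$ is
the supremum of the cardinalities of the $\omega$-spread subsets of $I$.
\end{definition}

Since $\kappa\le1$, subsets of an $\omega$-spread set are $\omega$-spread.

\begin{definition}
\label{defdens}
Let $N$ be a function of intervals with values in $[0,\infty]$. For $d>0$, put
$$
\ell_d(x)=\sup\{|I|:\ x\in I,\ N(I)\ge d|I|\}\qquad(\sup\varnothing=0).
$$
The \emph{density} of $N$ is
$$
D(N)=\inf\Bigl\{d>0:\ \int_\R\frac{\ell_d(x)}{1+x^2}\,dx<\infty\Bigr\}.
$$
\end{definition}

The set $\{\ell_d>t\}$ is a union of intervals, so $\ell_d$ is a Borel function.
It decreases as $d$ increases. Here is our main result.

\begin{theorem}
\label{main}
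For every function $\omega:\R\to[0,1]$,
$$
\tau(\omega)=D(N_\omega).
$$
In particular, $\omega$ is a Beurling--Malliavin majorant if and only if the
functions $\ell_d$ associated with $N_\omega$ satisfy $\int\ell_d\,d\Pi<\infty$
for all $d>0$.
\end{theorem}

Requiring $f\in L^2(\R)$ does not change $\tau(\omega)$, since $f$ can be
multiplied by $\sin(\eps z)/(\eps z)$. If $\omega$ is measurable and
$|f|\le\omega$ is only required almost everywhere, one applies the theorem to
the essential lower limit of $\omega$.

We turn to summatory conditions. Let $\mu$ be a locally finite positive Borel
measure on $\R$, for instance $\sum_k t_k\delta_{\lambda_k}$ with
$|\lambda_k|\to\infty$, and let $0<p<\infty$. Let $\tau_p(\mu)$ be the infimum
of those $a>0$ for which some nonzero $f\in\B_a$ satisfies
$\int|f|^p\,d\mu<\infty$. Put $Z_0(I)=1$,
$$
Z_n(I)=\int_{I^n}\prod_{i<j}\Bigl(\frac{|x_i-x_j|}{|I|}\Bigr)^{p}\,
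d\mu(x_1)\cdots d\mu(x_n),\qquad n\ge1,
$$
and $N_{\mu,p}(I)=\inf\{n\ge0:\ Z_{n+1}(I)\le Z_n(I)\}$.

\begin{theorem}
\label{mainsum}
For all such $\mu$ and $p$, we have $\tau_p(\mu)=D(N_{\mu,p})$.
\end{theorem}

For separated sequences, the answer reduces to counting points.

\begin{corollary}
\label{sep}
Let $\{\lambda_k\}\subset\R$ satisfy $\inf_{j\ne k}|\lambda_j-\lambda_k|>0$, let
$t_k>0$ be arbitrary, and let $\mu=\sum_kt_k\delta_{\lambda_k}$. Then, for every
$p$,
$$
\tau_p(\mu)=D(M),\qquad\text{where }\ M(I)=\#\{k:\ \lambda_k\in I,\ t_k\ge e^{|I|}\}.
$$
This number does not change if $\{\log^+t_k\}$ is replaced by a comparable
sequence.
\end{corollary}

The last assertion is the analogue of \cite[Theorem 1.4(a)]{ET}. That theorem is
proved by raising $f$ to a power, which here would increase the type.

In the disk we take for $\kappa$ the pseudohyperbolic distance
$d_G(z,w)=|z-w|/|1-\bar wz|$. For a finite set $F\subset\Dd$, let
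$S(F)=\sum_{z\in F}(1-|z|)$.

\begin{theorem}
\label{disk}
a) Let $\omega:\Dd\to[0,1]$ be arbitrary. There is $f\in H^\infty$,
$f\not\equiv0$, with $|f|\le\omega$ if and only if $S(F)$ is bounded as $F$ runs
over the $\omega$-spread subsets of $\Dd$.

b) Let $z_1,z_2,\dots$ be distinct points of $\Dd$ and let $t_k>0$. For a finite
subset $F$ of the sequence, put
$$
W(F)=\prod_{z_k\in F}\frac{t_k}{1-|z_k|}\prod_{z_j,z_k\in F,\ j<k}d_G(z_j,z_k).
$$
There is $f\in H^\infty$, $f\not\equiv0$, with $\sum_kt_k|f(z_k)|<\infty$ if and
only if
\begin{equation}
\label{gibbs}
\sup_n\ \frac{\sum_{F\subset\{z_1,\dots,z_n\}}S(F)W(F)}
{\sum_{F\subset\{z_1,\dots,z_n\}}W(F)}<\infty .
\end{equation}
\end{theorem}

Part (a), with $\omega=1$ off the sequence, answers the question of Pau and
Thomas. Part (b), with $t_k=(1-|z_k|)e^{\theta(1-|z_k|)}$, describes the
$\theta$-thin sequences of \cite{ET}.

The proofs combine several classical ideas: weighted Fekete points \cite{ST},
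Lagrange interpolation, an averaged Jensen formula, and short partitions of the
line. Blaschke products of Fekete type were used with interpolation by Trong and
Truong \cite{TT}, to estimate functions that are small on a subset of $\Dd$. A
Poisson integrable length function, in the spirit of $\ell_d$, appears in a lemma
attributed to Beurling in \cite{Ko94}. Logarithmic energy on short partitions
enters Poltoratski's solution \cite{Po} of the type problem, which is a different
question. We use both theorems of Beurling and Malliavin and do not reprove
them. As in their density theorem, nothing is asserted at the critical type
itself.

Section \ref{local} collects local conditions, from which Theorems \ref{main},
\ref{mainsum} and \ref{disk} are deduced in Section \ref{proofs}. Two of the
lemmas are proved in Section \ref{prooflemmas}. In Section \ref{further} we prove
Corollary \ref{sep}, express the density through capacities for weights that are
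regular at unit scale, and give an application to approximation.

\section{Some local necessary and sufficient conditions}
\label{local}

Recall that if $f\in\B_a$ and $|f|\le1$ on $\R$, then
$|f(z)|\le e^{\pi a|\im z|}$, and $\int\log(1/|f|)\,d\Pi<\infty$ unless
$f\equiv0$. A family of intervals with disjoint interiors is \emph{short} if
$\sum|I|^2/(1+\dist(0,I)^2)<\infty$. We shall need the following results of
\cite{BM1} and \cite{BM2}, respectively; see also \cite[Chapters IX--XI]{Ko}.

\begin{theoremA}
If $\Omega\ge0$ is a Lipschitz function on $\R$ and $\int\Omega\,d\Pi<\infty$,
then $\tau(e^{-\Omega})=0$.
\end{theoremA}

\begin{theoremB}
Let $\Lambda$ be a locally finite real sequence, with repetitions allowed, and
let $d>0$. Suppose that for every $d'>d$, each family of intervals $J$ with
disjoint interiors and with $\#(\Lambda\cap J)\ge d'|J|$ is short. Then for every
$b>d$ there is $g\in\B_b$, $g\not\equiv0$, which vanishes on $\Lambda$, counting
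multiplicities.
\end{theoremB}

Our first lemma produces small functions from spread sets.

\begin{lemma}
\label{fekete}
In the setting of Definition \ref{defspread}, let $E\subset X$ be finite and let
$\delta>0$. There is an $\omega$-spread set $F\subset E$ such that
$$
\prod_{y\in F}\kappa(x,y)\le\max(\omega(x),\delta)\qquad\text{for all }x\in E.
$$
\end{lemma}

\begin{proof}
Let $\omega_\delta=\max(\omega,\delta)$. Among all subsets of $E$, of any
cardinality, choose $F$ maximizing
$$
V(F)=\prod_{x\in F}\frac1{\omega_\delta(x)}\prod_{\{x,y\}\subset F,\ x\neq y}\kappa(x,y),
\qquad V(\varnothing)=1.
$$
For $x\in F$, the inequality $V(F)\ge V(F\setminus\{x\})$ gives \eqref{spread}.
For $x\in E\setminus F$, the inequality $V(F\cup\{x\})\le V(F)$ gives the
required bound. For $x\in F$ that bound is trivial.
\end{proof}

\begin{lemma}
\label{poly}
If $N_\omega(I)<\infty$, there is a monic polynomial $P$ of degree
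$n\le N_\omega(I)$, with all its zeros in $I$, such that $|P|\le|I|^n\omega$ on
$I$.
\end{lemma}

\begin{proof}
We may assume that $|I|=1$. The monic polynomials of degree at most
$N_\omega(I)$ with all zeros in $I$ form a compact set. By Lemma \ref{fekete},
its closed subsets $\{P:|P(x)|\le\max(\omega(x),\delta)\}$, where $x\in I$ and
$\delta>0$, have the finite intersection property.
\end{proof}

For measures, an average takes the place of the maximum.

\begin{lemma}
\label{average}
a) If $n=N_{\mu,p}(I)<\infty$, there is a monic polynomial $P$ of degree $n$,
with all its zeros in $I$, such that $\int_I|P|^p\,d\mu\le|I|^{np}$.

b) Let $1\le n\le N_{\mu,p}(I)$, and let $f$ be continuous with
$\int_I|f|^p\,d\mu\le1$. There is a set $F\subset I$ of $n$ points such that
$$
|f(x)|\le n^{1/p}\prod_{y\in F\setminus\{x\}}\frac{|x-y|}{|I|}\qquad
\text{for all }x\in F.
$$
\end{lemma}

\begin{proof}
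Assume again that $|I|=1$. In both cases $1=Z_0<Z_1<\dots<Z_n$, so
$Z_n^{-1}\prod_{i<j}|x_i-x_j|^p\,d\mu^n$ is a probability measure on $I^n$. It is
carried by the $n$-tuples of distinct points. Denote the expectation by $\E$. In
case (a),
$$
\E\int_I\prod_{j=1}^n|x-x_j|^p\,d\mu(x)=\frac{Z_{n+1}}{Z_n}\le1 .
$$
In case (b),
$$
\E\sum_{j=1}^n\frac{|f(x_j)|^p}{\prod_{i\ne j}|x_i-x_j|^p}
\le\frac{nZ_{n-1}}{Z_n}\int_I|f|^p\,d\mu\le n .
$$
In each case, choose an $n$-tuple of distinct points at which the random
variable does not exceed its mean.
\end{proof}

The next lemma gives the necessary condition, with the sharp constant. It says
that a function which is small on a large spread set is exponentially small on a
fixed proportion of the doubled interval.

\begin{lemma}
\label{small}
Let $0<a<d$ and $q\ge0$. There are $c\in(0,1)$ and $R>0$, depending only on $a$,
$d$ and $q$, with the following property. Let $f$ be entire with
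$|f(z)|\le e^{\pi a|\im z|}$, let $|I|\ge R$, and let $F\subset I$ be a set of
$n\ge d|I|$ points such that
\begin{equation}
\label{hyp}
|f(x)|\le n^q\prod_{y\in F\setminus\{x\}}\frac{|x-y|}{|I|}\qquad\text{for all }x\in F.
\end{equation}
Then $|f|\le e^{-c|I|}$ on a subset of $2I$ of measure at least $c|I|$.
\end{lemma}

To pass from single intervals to the whole line we use a covering lemma. For a
measurable function $\varphi:\R\to[0,\infty]$ and $0<c\le1$, let
$$
\I(\varphi,c)=\bigl\{I:\ |\{x\in I:\varphi(x)\ge c|I|\}|\ge c|I|\bigr\}.
$$

\begin{lemma}
\label{cover}
Suppose that $\int\varphi\,d\Pi<\infty$.

a) There is a function $L:\R\to[1,\infty)$ with $|L(x)-L(y)|\le\frac12|x-y|$ and
$\int L\,d\Pi<\infty$, such that $L(x)>|I|$ whenever $x\in I\in\I(\varphi,c)$.

b) Every subfamily of $\I(\varphi,c)$ with disjoint interiors is short.
\end{lemma}

Lemmas \ref{small} and \ref{cover} are proved in Section \ref{prooflemmas}. We
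end with the counterpart of Lemma \ref{small} in the disk. Let
$b_z(\zeta)=(\zeta-z)/(1-\bar z\zeta)$ and $B_F=\prod_{z\in F}b_z$. For
$f\in H^\infty$, write $m(f)=\max_{|\zeta|\le1/2}|f(\zeta)|$ and
$$
T(f,F)=\sum_{z\in F}(1-|z|)\frac{|f(z)|}{|B_{F\setminus\{z\}}(z)|}.
$$

\begin{lemma}
\label{disklemma}
Let $F\subset\Dd$ be finite and $\|f\|_\infty\le1$. Then
$$
m(B_F)\ge e^{-2S(F)},\qquad m(f)\le5\,(1+T(f,F))\,e^{-S(F)/6}.
$$
\end{lemma}

\begin{proof}
The mean of $\log|b_z|$ over the circle $|\zeta|=1/2$ is
$\log\max(|z|,1/2)\ge-2(1-|z|)$. This gives the first inequality.

Let $|\zeta|\le1/2$, $\zeta\notin F$. Apply the residue theorem to
$f(u)/((u-\zeta)B_F(u))$ on circles $|u|=r$, and let $r\to1$. We get
$$
\Bigl|\frac{f(\zeta)}{B_F(\zeta)}+\sum_{z\in F}\frac{f(z)}{(z-\zeta)B_F'(z)}\Bigr|\le2 .
$$
Here $|B_F'(z)|=|B_{F\setminus\{z\}}(z)|/(1-|z|^2)$, and
$|B_F(\zeta)|/|z-\zeta|\le2|B_{F\setminus\{z\}}(\zeta)|$. Moreover
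$1-|b_z(\zeta)|^2\ge(1-|z|)/3$, so $|b_z(\zeta)|\le e^{-(1-|z|)/6}$. Therefore
$|f(\zeta)|\le(2+4T(f,F))e^{(1-S(F))/6}$, and the second inequality follows.
\end{proof}

\section{Proofs of the main results}
\label{proofs}

We prove Theorems \ref{main} and \ref{mainsum} together. In the first case
$N=N_\omega$, $\tau=\tau(\omega)$, and we put $p=1$. In the second case
$N=N_{\mu,p}$ and $\tau=\tau_p(\mu)$.

\begin{proof}[Proof of the inequality $D(N)\le\tau$]
Let $f\in\B_a$, $f\not\equiv0$, satisfy $|f|\le\omega$ in the first case, and
$\int|f|^p\,d\mu<\infty$ in the second. In the second case we multiply $f$ by a
constant so that $|f|\le1$ on $\R$ and $\int|f|^p\,d\mu\le1$. Then
$\varphi=\log(1/|f|)$ is nonnegative and $\Pi$-integrable.

Fix $d>a$, and take $c$ and $R$ from Lemma \ref{small} with $q=1/p$. Let
$|I|\ge R$ and $N(I)\ge d|I|$, so that $N(I)\ge n:=\lceil d|I|\rceil$. There is a
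set $F\subset I$ of $n$ points satisfying \eqref{hyp}: in the first case any
$\omega$-spread set of $n$ points will do, and in the second we use Lemma
\ref{average}(b). By Lemma \ref{small}, $2I\in\I(\varphi,c/2)$. Lemma
\ref{cover}(a) now gives a $\Pi$-integrable function $L$ with $\ell_d\le R+L$.
Hence $D(N)\le d$ for every $d>a$.
\end{proof}

\begin{proof}[Proof of the inequality $\tau\le D(N)$]
Suppose that $\int\ell_d\,d\Pi<\infty$. Every interval with $N(I)\ge d|I|$
belongs to $\I(\ell_d,1)$. Let $L$ be given by Lemma \ref{cover}(a) for this
family. Put
$$
x_0=0,\qquad x_{k+1}=x_k+L(x_k)\ \ (k\ge0),\qquad x_{k-1}=x_k-L(x_k)\ \ (k\le0).
$$
The intervals $I_k=[x_k,x_{k+1}]$ have length at least $1$ and cover $\R$. At one
endpoint of $I_k$ we have $L=|I_k|$. It follows that $I_k\notin\I(\ell_d,1)$, and
that
\begin{equation}
\label{partition}
N(I_k)<d|I_k|,\qquad L\ge|I_k|/2\ \text{ on }I_k .
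\end{equation}
Let $P_k$ be the polynomial given for $I_k$ by Lemma \ref{poly} or Lemma
\ref{average}(a). Its degree $n_k$ is less than $d|I_k|$. Let $\Lambda$ be the
sequence of the zeros of all the $P_k$, with multiplicities added.

We check the hypothesis of Theorem B. Let $J$ be an interval and
$L_J=\max_JL$. By \eqref{partition}, each $I_k$ meeting $J$ has length at most
$2L_J$. Hence
$$
\#(\Lambda\cap J)\le d\,(|J|+4L_J).
$$
So if $\#(\Lambda\cap J)\ge d'|J|$ with $d'>d$, then $L_J\ge c|J|$, where
$c=\min\{\frac12,\frac{d'-d}{4d}\}$. By the Lipschitz condition, $L\ge c|J|/2$ on
a subinterval of $J$ of length $c|J|$, so that $J\in\I(L,c/2)$. By Lemma
\ref{cover}(b), any family of such intervals with disjoint interiors is short.

Fix $b>d$. Theorem B gives $g\in\B_b$, $g\not\equiv0$, which vanishes on
$\Lambda$ and satisfies $|g|\le1$ on $\R$. The function $g/P_k$ is entire. On the
circle of radius $\frac32|I_k|$ about the midpoint of $I_k$, we have
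$|P_k|\ge|I_k|^{n_k}$ and $|g|\le e^{3\pi b|I_k|/2}$. By the maximum principle
and \eqref{partition},
$$
|g(x)|\le e^{3\pi bL(x)}\,\frac{|P_k(x)|}{|I_k|^{n_k}},\qquad x\in I_k .
$$

Apply Theorem A to $\Omega(x)=3\pi bL(x)+p^{-1}\log(1+x^2)$. For any $\eps>0$, we
obtain $h\in\B_\eps$, $h\not\equiv0$, with $|h|\le e^{-\Omega}$ on $\R$. Then
$f=gh$ is a nonzero element of $\B_{b+\eps}$, and
$$
|f(x)|\le(1+x^2)^{-1/p}\,\frac{|P_k(x)|}{|I_k|^{n_k}},\qquad x\in I_k .
$$
In the first case this gives $|f|\le\omega$ on $\R$. In the second it gives
$$
\int|f|^p\,d\mu\le\sum_k\max_{x\in I_k}\frac1{1+x^2}<\infty .
$$
Thus $\tau\le b+\eps$. Letting $b\to d$ and $\eps\to0$, we get $\tau\le d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{disk} (a)]
Let $f\not\equiv0$ and $|f|\le\omega$. If $F$ is $\omega$-spread, then
$T(f,F)\le S(F)$. By Lemma \ref{disklemma},
$$
0<m(f)\le5(1+S(F))e^{-S(F)/6},
$$
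so $S(F)$ is bounded.

Conversely, suppose that $S(F)\le C$ for all $\omega$-spread sets. The family
$\mathcal K=\{f\in H^\infty:\|f\|_\infty\le1,\ m(f)\ge e^{-2C}\}$ is compact for
locally uniform convergence. By Lemma \ref{disklemma}, it contains $B_F$ for
every $\omega$-spread $F$. By Lemma \ref{fekete}, the closed sets
$\{f\in\mathcal K:|f(z)|\le\max(\omega(z),\delta)\}$, where $z\in\Dd$ and
$\delta>0$, have the finite intersection property. Any common element is the
required function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{disk} (b)]
Choose $F\subset\{z_1,\dots,z_n\}$ at random, with probability proportional to
$W(F)$, and let $\E_n$ be the expectation. Condition \eqref{gibbs} says that
$\E_nS(F)$ is bounded. If $z_k\notin F$, then
$$
(1-|z_k|)\,W(F\cup\{z_k\})=t_k|B_F(z_k)|\,W(F).
$$
Sum this identity over $k\le n$ and $F\not\ni z_k$, first as it stands, and then
after multiplication by $|f(z_k)/B_F(z_k)|$. Since $B_F=0$ on $F$, we obtain
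\begin{equation}
\label{identities}
\E_nS(F)=\E_n\sum_{k\le n}t_k|B_F(z_k)|,\qquad
\E_nT(f,F)\le\sum_{k\le n}t_k|f(z_k)| .
\end{equation}

Suppose that $f\not\equiv0$, $\|f\|_\infty\le1$ and $\sum_kt_k|f(z_k)|<\infty$. By
Lemma \ref{disklemma}, $S(F)\le6\log(5/m(f))+6T(f,F)$. Taking expectations and
using \eqref{identities}, we get \eqref{gibbs}.

Conversely, suppose that $\E_nS(F)\le C$ for all $n$. By \eqref{identities},
there are sets $F_n$ with
$$
S(F_n)+\sum_{k\le n}t_k|B_{F_n}(z_k)|\le2C .
$$
Let $f$ be a locally uniform limit of a subsequence of $\{B_{F_n}\}$. Then
$m(f)\ge e^{-4C}$ by Lemma \ref{disklemma}, and $\sum_kt_k|f(z_k)|\le2C$ by
Fatou's lemma.
\end{proof}

\section{Proof of Lemmas \ref{small} and \ref{cover}}
\label{prooflemmas}

\begin{proof}[Proof of Lemma \ref{small}]
Divide $I$ into eight equal intervals. One of them, $J$, is such that
$G=F\cap J$ has $m\ge n/8\ge d|J|$ points. The factors in \eqref{hyp} are at most
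$1$, so \eqref{hyp} remains true with the product taken over $G\setminus\{x\}$.
Let
$$
Q(z)=\sum_{x\in G}f(x)\prod_{y\in G\setminus\{x\}}\frac{z-y}{x-y},\qquad
U=\{z\in\mathbb C:\dist(z,J)\le|J|\}.
$$
For $z\in U$ and $y\in G$ we have $|z-y|\le|I|/4$. Hence, if $R$ is large enough,
\begin{equation}
\label{lagrange}
|Q(z)|\le m(8m)^q\,4^{1-m}\le e^{-m},\qquad z\in U .
\end{equation}
The function $g=f-Q$ vanishes on $G$, and $|g(z)|\le2e^{\pi a|\im z|}$ on $U$.

Since $a<d$, we can fix $\eps\in(0,1/2)$ and $K\ge1$, depending only on $a$ and
$d$, such that
$$
\gamma:=\eps\Bigl(\frac{1-e^{-K}}{1+2\eps}-\frac ad\Bigr)>0 .
$$
Let $h=\eps|J|$ and $J^*=(1+2\eps)J\subset2I$. For $t\in J^*$, the disk
$\{|z-t|\le h\}$ lies in $U$. The mean of $\pi a|\im z|$ over its boundary is
$2ah$. So Jensen's formula gives
\begin{equation}
\label{jensen}
\log|g(t)|\le\log2+2ah-\Sigma(t),\qquad
\Sigma(t):=\sum_{x\in G}\min\Bigl(K,\log^+\frac h{|t-x|}\Bigr).
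\end{equation}
Each term of $\Sigma$ is supported in $J^*$ and has integral $2h(1-e^{-K})$. Also
$2ah\le2\eps ma/d$. Therefore
$$
\frac1{|J^*|}\int_{J^*}(\Sigma(t)-2ah)\,dt\ge
2\eps m\,\frac{1-e^{-K}}{1+2\eps}-2\eps m\,\frac ad=2\gamma m .
$$
Since $\Sigma\le Km$, the set $A=\{t\in J^*:\Sigma(t)-2ah\ge\gamma m\}$ has
measure at least $\gamma|J^*|/K\ge\gamma|I|/(8K)$. On $A$, by \eqref{lagrange}
and \eqref{jensen},
$$
|f|\le|g|+|Q|\le3e^{-\gamma m}\le3e^{-\gamma d|I|/8}.
$$
It remains to take $c=\min\{\gamma/(8K),\gamma d/16\}$, and to increase $R$ if
necessary.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cover}]
For $I\in\I(\varphi,c)$, let $A_I=\{x\in I:\varphi(x)\ge c|I|\}$ and
$r=r(I)=\max_{x\in I}|x|$. Suppose that $|I|\ge r/20$. Then the part of $A_I$
where $|x|\ge cr/80$ has measure at least $cr/40$, so
$$
\int_{|x|\ge cr/80}\varphi\,d\Pi\ge\frac{c^2r^2}{800(1+r^2)} .
$$
This is impossible for large $r$. Since $|I|\le2r$, there is $R>0$ such that
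every interval of the family
$$
\I'=\{I\in\I(\varphi,c):|I|>R\}
$$
satisfies $|I|<r(I)/20$. For $I\in\I'$ we have $0.6\,r\le|x|\le1.4\,r$ on $15I$,
so the density of $\Pi$ varies there by a factor less than $6$. Consequently,
\begin{equation}
\label{doubling}
\Pi(15I)\le\frac{90}c\,\Pi(A_I),\qquad
\frac{|I|^2}{1+\dist(0,I)^2}\le\frac6{c^2}\int_I\varphi\,d\Pi,\qquad I\in\I' .
\end{equation}
If $|I|\le R$, then $|I|^2/(1+\dist(0,I)^2)\le C(R)\,\Pi(I)$. Together with the
second inequality in \eqref{doubling}, this proves (b).

For (a), put
$$
L_0(x)=\sup_{I\in\I'}\bigl(|I|-\tfrac12\dist(x,I)\bigr)^+ .
$$
This is a supremum of $\frac12$-Lipschitz functions vanishing at $0$, so it is
finite and $\frac12$-Lipschitz. Let $t>0$. Each point of $\{L_0>t\}$ is interior
to $5I$ for some $I\in\I'$ with $|I|>t$. Cover a compact subset of $\{L_0>t\}$ by
finitely many such intervals $5I$. By Vitali's lemma, we can select disjoint ones
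for which the intervals $15I$ still cover the compact set. The corresponding sets
$A_I$ are disjoint and lie in $\{\varphi>ct\}$. So \eqref{doubling} gives
$$
\Pi(\{L_0>t\})\le\frac{90}c\,\Pi(\{\varphi>ct\}).
$$
Integrating in $t$, we get $\int L_0\,d\Pi<\infty$. The function $L=1+R+L_0$ has
the required properties.
\end{proof}

\section{Further properties of the density}
\label{further}

The density is insensitive to many changes of the counting function. This allows
us to replace $N_\omega$ by simpler quantities with no loss in the constant.

\begin{lemma}
\label{compare}
Let $N$ and $N'$ be functions of intervals. Suppose that for all $0<d'<d$ there
are $c\in(0,1)$ and $R>0$ with the following property: whenever $|I|\ge R$ and
$N(I)\ge d|I|$, there is an interval $J\subset2I$ with $|J|\ge c|I|$ and
$N'(J)\ge d'|J|$. Then $D(N)\le D(N')$.
\end{lemma}

\begin{proof}
Let $d>d'>D(N')$, and let $\varphi$ be the function $\ell_{d'}$ associated with
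$N'$. It is $\Pi$-integrable, and $2I\in\I(\varphi,c/2)$ for every $I$ as in the
statement. By Lemma \ref{cover}(a), the function $\ell_d$ associated with $N$ is
$\Pi$-integrable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sep}]
Let $\delta=\inf_{j\ne k}|\lambda_j-\lambda_k|$. Put $\omega=e^{-\Omega}$, where
$\Omega(\lambda_k)=p^{-1}\log^+t_k$ and $\Omega=0$ elsewhere. If $f$ is bounded
on $\R$ and $\int|f|^p\,d\mu<\infty$, then a nonzero multiple of $f$ is majorized
by $\omega$. If $|f|\le\omega$ and $|h|^p\le(1+x^2)^{-1}$, then
$\int|fh|^p\,d\mu<\infty$, and $h\not\equiv0$ can be taken of arbitrarily small
type. Hence $\tau_p(\mu)=\tau(\omega)=D(N_\omega)$.

For $s>0$, let $M_s(I)=\#\{k:\lambda_k\in I,\ \Omega(\lambda_k)\ge s|I|\}$. We
claim that $D(N_\omega)=D(M_s)$ for every $s$. Since $M=M_{1/p}$, this gives the
formula. The freedom in $s$ gives the last assertion of the corollary.

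Suppose that $N_\omega(I)\ge d|I|$. Fix an integer $\nu$ with
$d\log\nu\ge2s$, and divide $I$ into $\nu$ equal parts. One of them, $J$,
contains $m\ge d|J|$ points of a set which is $\omega$-spread in $I$. At each of
these points, by \eqref{spread},
$$
\Omega\ge(m-1)\log\nu\ge s|J|,
$$
provided that $d|J|\ge2$. In particular these points belong to the sequence, and
$M_s(J)\ge d|J|$. By Lemma \ref{compare}, $D(N_\omega)\le D(M_s)$.

Suppose now that $M_s(I)\ge d|I|$. Fix an integer $\nu\ge2/(s\delta)$, and divide
$I$ into $\nu$ equal parts. One of them, $J$, contains a set $G$ of at least
$d|J|$ points $\lambda_k$ with $\Omega(\lambda_k)\ge s|I|$. For $x\in G$,
$$
\sum_{y\in G\setminus\{x\}}\log\frac{|J|}{|x-y|}
\le2\sum_{1\le j\le|J|/\delta}\log\frac{|J|}{j\delta}
\le\frac{2|J|}\delta\le s|I|\le\Omega(x).
$$
So $G$ is $\omega$-spread in $J$, and $N_\omega(J)\ge d|J|$. By Lemma
\ref{compare}, $D(M_s)\le D(N_\omega)$.
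\end{proof}

\noindent{\bf Example.}
Let $\theta_1,\dots,\theta_q$ be nonnegative nondecreasing functions on
$[0,\infty)$. Let $\mu=\sum_{n\in\mathbb Z}t_n\delta_n$, where
$t_n=\exp\theta_j(|n|)$ for $n\equiv j\pmod q$. Let
$\theta_1^*(x)\ge\dots\ge\theta_q^*(x)$ be the numbers $\theta_j(x)$ in
decreasing order, and let $k$ be the number of indices $j$ with
$\int_1^\infty\theta_j^*(x)x^{-2}dx=\infty$. Then $\tau_p(\mu)=k/q$.

Indeed, if $0<d<k/q$ and $x$ is large, then $I=[x,x+\theta_k^*(x)]$ satisfies
$M(I)\ge d|I|$. So $\ell_d(x)\ge\theta_k^*(x)$, and $D(M)\ge k/q$. For the
reverse inequality we may assume that $k<q$. If $d>k/q$, $M(I)\ge d|I|$ and $|I|$
is large, then at least $k+1$ residue classes contribute to $M(I)$. Hence
$|I|\le\theta_{k+1}^*(|x|+|I|)$ for $x\in I$. As $\theta_{k+1}^*(r)=o(r)$, we get
$\ell_d(x)\le C+\theta_{k+1}^*(2|x|+C)$, which is $\Pi$-integrable.

Thus decrease conditions on different residue classes add up only when they are
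strong at the same places.

\medskip

For weights with some regularity at unit scale, finite sets can be replaced by
measures. For $\Omega\ge0$, let $C_\Omega(I)$ be the supremum of $\nu(K)$ over
all compact sets $K\subset I$ and all finite positive measures $\nu$ on $K$ such
that
$$
U_I^\nu(x):=\int\log\frac{|I|}{|x-y|}\,d\nu(y)\le\Omega(x)\qquad\text{for all }x\in K .
$$
For instance, if $\Omega$ equals a constant $H$ on a compact set $E\subset I$ and
vanishes on $I\setminus E$, then $C_\Omega(I)=H/\log(|I|/\capa E)$, where $\capa$
is the logarithmic capacity. So the next statement is a test of Wiener type.

\begin{proposition}
\label{wiener}
Let $\Omega\ge0$ be locally bounded. Suppose that every $x\in\R$ lies in an
interval $J_x$ of length $1$ on which $\Omega\ge\Omega(x)$. Then
$\tau(e^{-\Omega})=D(C_\Omega)$.
\end{proposition}

\begin{proof}
Let $\omega=e^{-\Omega}$. We first show that $C_\Omega(I)\le N_\omega(I)$. We may
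assume that $N_\omega(I)<\infty$. Let $P$ be the polynomial of Lemma \ref{poly},
of degree $n$. Let $K$ and $\nu\ne0$ be as in the definition of $C_\Omega(I)$.
Then $\nu$ has finite energy, so $\capa K>0$ and $\nu$ does not charge polar
sets. Let $\sigma$ be the equilibrium measure of $K$, and let
$V=\log(|I|/\capa K)>0$. By Frostman's theorem, $U_I^\sigma\le V$ everywhere,
with equality quasi-everywhere on $K$. Hence
$$
V\nu(K)=\int U_I^\sigma\,d\nu=\int U_I^\nu\,d\sigma
\le\int\log\frac{|I|^n}{|P|}\,d\sigma\le nV .
$$
Thus $D(C_\Omega)\le D(N_\omega)$.

Conversely, let $N_\omega(I)\ge d|I|$ with $|I|$ large, and divide $I$ into $300$
equal parts. One of them, $J$, contains a set $G$ of $m\ge d|J|$ points which is
$\omega$-spread in $I$. Let $J'$ be $J$ extended by $1$ on each side. Then
$J'\subset2I$ and $|I|\ge e^5|J'|$. Let $\nu$ be the sum of the Lebesgue measures
of the intervals $J_y$, $y\in G$, and let $K\subset J'$ be their union.

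Fix $x\in G$ and $s\in J_x$. For every $y\in G$, the integral
$\int_{J_y}\log(|J'|/|s-t|)\,dt$ is at most $\log|J'|+2$. If $|x-y|\ge4$, then
$|s-t|\ge|x-y|/2$ on $J_y$. So for all $y\ne x$ the integral is at most
$$
\log\frac{|J'|}{|x-y|}+4\le\log\frac{|I|}{|x-y|}-1 .
$$
By \eqref{spread}, and since $|I|$ is large,
$$
U_{J'}^\nu(s)\le\log|J'|+2+\Omega(x)-(m-1)\le\Omega(x)\le\Omega(s).
$$
Hence $C_\Omega(J')\ge m\ge d(|J'|-2)$. Lemma \ref{compare} gives
$D(N_\omega)\le D(C_\Omega)$, and Theorem \ref{main} completes the proof.
\end{proof}

Finally, we find the radius of completeness of a system of exponentials when the
coefficients are restricted in size. The duality used here is classical; see
\cite{DF}.

\begin{corollary}
\label{approx}
Let $\lambda_k$ be distinct real numbers with $|\lambda_k|\to\infty$, let $t_k>0$,
and let $\mu=\sum_kt_k\delta_{\lambda_k}$. The finite sums
$\sum_kc_ke^{i\lambda_ks}$ with $|c_k|\le t_k$ are dense in $L^2(-\pi a,\pi a)$
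if $a<D(N_{\mu,1})$, and are not dense if $a>D(N_{\mu,1})$.
\end{corollary}

\begin{proof}
These sums form a convex balanced set. By the Hahn--Banach theorem, it fails to
be dense exactly when some nonzero continuous functional is bounded on it. For
the functional given by $\psi\in L^2(-\pi a,\pi a)$, the supremum of the modulus
over the set is $\sum_kt_k|f(\lambda_k)|$, where
$f(z)=\int\psi(s)e^{izs}ds\in\B_a$. Conversely, let $f\in\B_b$ with $b<a$. By the
Paley--Wiener theorem, $f(z)\sin(\eps z)/(\eps z)$ has this form for small
$\eps$. The conclusion now follows from Theorem \ref{mainsum}.
\end{proof}

\begin{thebibliography}{MNH}

\bibitem[BBH]{BBH} A. Baranov, A. Borichev, V. Havin, \emph{Majorants of
meromorphic functions with fixed poles}, arXiv:math/0605052.

\bibitem[BH]{BH} Yu. Belov, V. Havin, \emph{The Beurling--Malliavin multiplier
theorem and its analogs for the de Branges spaces}, arXiv:1309.7130.

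\bibitem[BM1]{BM1} A. Beurling, P. Malliavin, \emph{On Fourier transforms of
measures with compact support}, Acta Math. 107 (1962), 291--309.

\bibitem[BM2]{BM2} A. Beurling, P. Malliavin, \emph{On the closure of characters
and the zeros of entire functions}, Acta Math. 118 (1967), 79--93.

\bibitem[DF]{DF} P. Davis, K. Fan, \emph{Complete sequences and approximations in
normed linear spaces}, Duke Math. J. 24 (1957), 183--192.

\bibitem[Ei]{Ei} V. Ya. Eiderman, \emph{Decrease of a function analytic in the
half plane over a sequence of points}, Siberian Math. J. 24 (1983), 304--315.

\bibitem[EE]{EE} V. Ya. Eiderman, M. Ess\'en, \emph{Uniqueness theorems for
analytic and subharmonic functions}, St. Petersburg Math. J. 14 (2003), 889--952.

\bibitem[ET]{ET} V. Ya. Eiderman, P. J. Thomas, \emph{Equivalence of summatory
conditions along sequences for bounded holomorphic functions}, Complex Var.
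Theory Appl. 49 (2004); arXiv:math/0306376.

\bibitem[HM]{HM} V. Havin, J. Mashreghi, \emph{Admissible majorants for model
subspaces of $H^2$, I, II}, Canad. J. Math. 55 (2003), 1231--1301.

\bibitem[Ha]{Ha} W. K. Hayman, \emph{Identity theorems for functions of bounded
characteristic}, J. London Math. Soc. 58 (1998), 127--140.

\bibitem[Ko1]{Ko81} P. Koosis, \emph{Entire functions of exponential type as
multipliers for weight functions}, Pacific J. Math. 95 (1981), 105--123.

\bibitem[Ko2]{Ko} P. Koosis, \emph{The Logarithmic Integral II}, Cambridge Univ.
Press, 1992.

\bibitem[Ko3]{Ko94} P. Koosis, \emph{Construction of a certain superharmonic
majorant}, Ann. Inst. Fourier 44 (1994), 729--766.

\bibitem[Le]{Le} N. Levinson, \emph{Gap and Density Theorems}, Amer. Math. Soc.,
1940.

\bibitem[LS]{LS} Yu. Lyubarskii, K. Seip, \emph{A uniqueness theorem for bounded
analytic functions}, Bull. London Math. Soc. 29 (1997), 49--52.

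\bibitem[MNH]{MNH} J. Mashreghi, F. Nazarov, V. Havin, \emph{Beurling--Malliavin
multiplier theorem: the seventh proof}, St. Petersburg Math. J. 17 (2006),
699--744.

\bibitem[NPT]{NPT} A. Nicolau, J. Pau, P. J. Thomas, \emph{Smallness sets for
bounded holomorphic functions}, J. Anal. Math. 82 (2000), 119--148.

\bibitem[PT]{PT} J. Pau, P. J. Thomas, \emph{Decrease of bounded holomorphic
functions along discrete sets}, arXiv:math/0106048.

\bibitem[Po]{Po} A. Poltoratski, \emph{A problem on completeness of
exponentials}, Ann. of Math. 178 (2013), 983--1016.

\bibitem[ST]{ST} E. B. Saff, V. Totik, \emph{Logarithmic Potentials with External
Fields}, Springer, 1997.

\bibitem[TT]{TT} Dang Duc Trong, Tuyen Trung Truong, \emph{Nearly-optimal
estimates for the stability problem in Hardy spaces}, arXiv:0812.0075.

\bibitem[Va]{Va} I. Vasilyev, \emph{A generalization of the Beurling--Malliavin
majorant theorem}, Anal. PDE 17 (2024), 3355--3369.

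\bibitem[We]{We} L. Wei, \emph{Radial Beurling--Malliavin multipliers: a
characterization and sharp logarithmic criteria}, arXiv:2611.35593.

\end{thebibliography}

\end{document}
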